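# Primitive $k$-normal elements and character sums over subspaces beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ and every $q\ge q_0(\varepsilon)$, we determine for all $n$ and all $k\le(1-\varepsilon)n$ whether $\mathbb F_{q^n}$ contains a primitive $k$-normal element. Earlier general results required either $k<n/2$ or $q>n^2$. The main input is a power-saving estimate for multiplicative character sums over arbitrary $\mathbb F_q$-subspaces of dimension $\varepsilon n$, with $q$ fixed. Subfields are the only obstruction.

## 1. Introduction

Let $E=\mathbb F_{q^n}$ with $n\ge2$, and let $\sigma(\alpha)=\alpha^q$. Subspaces of finite fields are $\mathbb F_q$-subspaces, subfields contain $\mathbb F_q$, and multiplicative characters vanish at $0$. A *subfield line* is a set $cK$, where $c\in E^\times$ and $K\subseteq E$ is a subfield.

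The *$\mathbb F_q$-order* of $\alpha\in E$ is the monic polynomial $g\mid x^n-1$ of least degree with $g(\sigma)\alpha=0$. There are $\Phi_q(g)=|(\mathbb F_q[x]/g)^\times|$ elements of $\mathbb F_q$-order $g$. They are called *$k$-normal* when $\deg g=n-k$. Huczynska, Mullen, Panario and Thomson [HMPT, Problem 6.3] asked when a primitive $k$-normal element exists.

Call a monic divisor $g$ of $x^n-1$ *admissible* if it divides no binomial $x^u-b\in\mathbb F_q[x]$ with $1\le u<n$. Reis [R2] observed that the $\mathbb F_q$-order of a primitive element is admissible. Indeed, $\alpha^{q^u}=b\alpha\ne0$ implies $\alpha^{(q^u-1)(q-1)}=1$, and this exponent is less than $q^n-1$.

### Previous results

* The cases $k=0,1,2$ were settled by Lenstra–Schoof [LS], Reis–Thomson [RT] and Aguirre–Neumann [AN], respectively.
* Reis [R1] treated $k\le(1/2-\varepsilon)n$ in large fields.
* Reis [R2] proved that an admissible divisor of degree $n-k$ suffices when $q>c(n)$. Aguirre, Mazzini and Neumann [AMN] made this explicit. Their criteria all require $q>n^2$.

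For fixed $q$, therefore, the range $k\ge n/2$ was known in general for only finitely many $n$. The difficulty is that the elements of $\mathbb F_q$-order $g$ lie in a subspace of dimension $d=n-k$, and the standard bound $q^{n/2}$ for a character sum over a subspace is trivial when $d\le n/2$.

For general subspaces below this barrier, Reis's estimate [R2], derived from Katz's [K1], needs $q>n^2$. An estimate of Chang, described in [R2], needs $q$ prime and $n\ll q/(\log q)^4$. With $q$ fixed, strong bounds are known for special subspaces. In particular, Sawin and Shusterman [SS] treat translates of $\langle1,\theta,\dots,\theta^{d-1}\rangle$ for $d\ge\varepsilon n$ and $q>e^2/\varepsilon^2$.

### New results

Throughout, $C$ is a sufficiently large absolute constant and $n_0(q)$ is sufficiently large in terms of $q$. Both are effective. We consider $1\le d\le n$ satisfying one of two conditions:

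* **(A)** $q\ge(2n/d)^C$;
* **(B)** $d\ge C(\log q)^5q^{-1/2}\,n$ and $n\ge n_0(q)$.

If $d\ge\varepsilon n$, then (A) holds for all $q\ge(2/\varepsilon)^C$, whatever the value of $n$.

**Theorem 1.** *Let $d=n-k$ satisfy (A) or (B). Then $E$ contains a primitive $k$-normal element if and only if $x^n-1$ has an admissible divisor of degree $d$.*

*For every such divisor $g$, the number of primitive elements of $\mathbb F_q$-order $g$ is*
$$(1+\vartheta)\,\Phi_q(g)\,\frac{\varphi(q^n-1)}{q^n-1},\qquad|\vartheta|\le\tfrac12 .$$
*Under (B), $\vartheta\to0$ uniformly in $g$ as $n\to\infty$ with $q$ fixed.*

Thus, for a fixed large $q$, the range $k<n/2$ is extended to $k\le(1-q^{-1/2+o(1)})n$, where $o(1)$ refers to $q\to\infty$. Frobenius invariance is not needed for our method.

**Theorem 2.** *Assume (A) or (B). An affine subspace of $E$ of dimension $d$ contains a primitive element unless it lies in a subfield line that contains no primitive element.*

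Both theorems rest on character sum estimates. Put
$$\Lambda=\log_2\frac{4n}{d},\qquad j=\Big\lceil\frac{d}{(600\Lambda)^5}\Big\rceil,\qquad\Delta=\Big(\frac{en}{j\sqrt q}\Big)^{j}.\tag{1}$$

**Theorem 3.** *Let $A\subseteq E$ be an affine subspace of dimension $d\ge1$, and let $\chi$ be a multiplicative character of $E$. Let $M$ be the maximum of $|A\cap cK|$ over subfield lines with $\chi$ trivial on $K^\times$, with $M=0$ if there are none. Then*
$$\Big|\sum_{a\in A}\chi(a)\Big|\le\Delta|A|+\frac{2n}{d}M .$$
*If $d\ge C(\log q)^5q^{-1/2}n$, then $\Delta\le|A|^{-\delta}$ for some $\delta=\delta(q)>0$.*

We deduce this from a form of Weil's bound valid on subspaces. For real $\rho>0$, call a subspace $W$ of a finite field $K$ *$\rho$-spread* if $\dim W\ge\rho$ and $W\cap cK'$ has codimension at least $\rho$ in $W$ for every proper subfield $K'\subset K$ and every $c\in K^\times$.

**Theorem 4.** *Let $W$ be $\rho$-spread in $K=\mathbb F_{q^t}$. Let $a_1,\dots,a_s\in\overline K$, with $s\ge1$, be pairwise non-conjugate over $K$. Let $\chi_b$ be a nontrivial multiplicative character of $K(a_b)$, and put $N=\sum_b[K(a_b):\mathbb F_q]$. Then*
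$$\Big|\sum_{w\in W}\prod_{b=1}^s\chi_b(w+a_b)\Big|\le\Big(\frac{eN}{j\sqrt q}\Big)^j|W|$$
*for every integer $j$ with $1\le j\le1+\rho\,\big(500\log_2(16t/\rho)\big)^{-4}$.*

Section 6 gives two further consequences: Mullin's conjecture on Peisert graphs in all sufficiently large characteristics, and a case of the Paley graph conjecture.

Our constants are large and have not been optimized. The problem of [HMPT] remains open for small $q$, such as $q=2$, and for $n-k=o(n)$ with $q$ fixed.

### Method

As in [K1] and [SS], the character sum is a trace of Frobenius on the cohomology of a hyperplane arrangement complement. In [SS] the arrangement has normal crossings away from finitely many points. For an arbitrary subspace it can be highly degenerate.

Section 3 proves a vanishing theorem in low degrees that tolerates such degeneracy. Its hypothesis is purely combinatorial. Section 2 verifies this hypothesis for spread subspaces by a probabilistic argument that uses the Galois symmetry of the arrangement. Combining local vanishing with Artin's theorem is an idea from the nonresonance theorems of Cohen, Dimca and Orlik [CDO].

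## 2. Linear relations among powers of Frobenius

Given vectors $(x_i)$, the span, rank and independence of a set of indices refer to the corresponding vectors. Call an index set $F$ *redundant* if each $x_i$ with $i\in F$ lies in the span of $F\setminus\{i\}$.

In this section $W$ is $\rho$-spread in $K=\mathbb F_{q^t}$, with $d=\dim W$ and $\lambda=\log_2(16t/\rho)\ge4$. The $K$-vector space $W^*=\operatorname{Hom}_{\mathbb F_q}(W,K)$ has dimension $d$ and contains the maps
$$x_i(w)=w^{q^i},\qquad i\in\mathbb Z/t.$$
The semilinear bijection $\phi$ of $W^*$ given by $(\phi y)(w)=y(w)^q$ satisfies $\phi x_i=x_{i+1}$. Subspaces of $W^*$ are $K$-subspaces.

**Lemma 2.1.** *Let $y\in W^*$ have rank $R>0$ as an $\mathbb F_q$-linear map. The vectors $\phi^uy$ span a space of dimension $R$. For any subspace $J\subseteq W^*$, at most $t\dim J/R$ residues $u$ satisfy $\phi^uy\in J$.*

*Proof.* The powers of Frobenius form a $K$-basis of $\operatorname{Hom}_{\mathbb F_q}(K,K)$. Hence the $\phi^uy$ span the space of all linear maps vanishing on $\ker y$, which has dimension $R$.

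Choose $R$ residues $u$ for which the $\phi^uy$ are independent. Every translate of this set of residues has the same property, so it contains at most $\dim J$ residues with $\phi^uy\in J$. Now average over the translates. ∎

In particular, the $x_i$ span $W^*$, and for uniformly random $i$,
$$\Pr(x_i\in J)\le\dim J/d.\tag{2}$$

A *binomial* is a vector $x_a-\gamma x_b$ with $a\ne b$ and $\gamma\in K^\times$. The ratio of two nonzero elements of its kernel lies in the proper subfield of $K$ fixed by $z\mapsto z^{q^{a-b}}$. Since $W$ is $\rho$-spread, **every binomial has rank at least $\rho$**.

For a subspace $J\subseteq W^*$, group the indices $a$ with $x_a\notin J$ into classes according to the line spanned by $x_a$ in $W^*/J$. Let $c_J(a)$ be the size of the class of $a$, and put $c_J(a)=\infty$ if $x_a\in J$. This quantity is nondecreasing in $J$. Set
$$B(J)=\{a:c_J(a)\ge2\}.$$

**Lemma 2.2.** *Every subspace $J_0\subseteq W^*$ satisfies $|B(J_0)|\le64\lambda t\dim J_0/\rho$.*

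*Proof.* Binomials are nonzero, so $B(0)$ is empty and we may assume $J_0\ne0$. Pair off indices within each class modulo $J_0$, and take singly the indices with $x_a\in J_0$. This gives a family $\mathcal Y\subset J_0$ of at least $|B(J_0)|/3$ vectors, each a binomial or a single $x_a$, with pairwise disjoint index sets.

Put $T=8t/\rho$ and
$$\Psi(J)=\sum_a\log_2\min(c_J(a),2T),\qquad\text{so that}\quad0\le\Psi(J)\le\lambda t.$$
We claim that if $\dim J\le\rho/8$, then for some $u$ the space $J'=J+\phi^uJ_0$ satisfies
$$\Psi(J')\ge\Psi(J)+|B(J_0)|/8.\tag{3}$$

Call $a$ *heavy* if $c_J(a)>T$. The heavy indices span a space of dimension at most $\dim J+t/T\le\rho/4$. By (2), there are at most $t/4$ of them.

Fix $y\in\mathcal Y$ and choose $u$ at random. The vector $\phi^uy$ has a heavy index with probability at most $1/2$. By Lemma 2.1, it lies in $J$ with probability at most $1/8$. So for some $u$, at least $3|\mathcal Y|/8\ge|B(J_0)|/8$ of the vectors $\phi^uy$ lie outside $J$ and have no heavy index.

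Each of these vectors has an index $a$ with $c_{J'}(a)\ge2c_J(a)$. This is clear if one of its indices has $x_a\in J'$. Otherwise the vector is a binomial $x_a-\gamma x_b$. Its two indices lie in different classes modulo $J$, since otherwise it would be a nonzero multiple of $x_a$ modulo $J$, forcing $x_a\in J'$. The two classes merge modulo $J'$, so the smaller one at least doubles.

The indices so obtained are distinct and not heavy. Each adds at least $1$ to $\Psi$, which proves (3).

Starting from $J=0$, we can apply (3) more than $\rho/(8\dim J_0)$ times. The bound $\Psi\le\lambda t$ gives the lemma. ∎

**Proposition 2.3.** *Let $j_0=\lfloor\rho/(500\lambda)^4\rfloor$. There is an independent set $I\subseteq\mathbb Z/t$, of some size $m>j_0$, such that every redundant set $F$ with $|F\cap I|\ge m-j_0$ has rank greater than $m$.*

*Proof.* No two of the $x_i$ are proportional, so $I=\{0\}$ works if $j_0=0$. Assume $j_0\ge1$, and put
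$$\theta=\frac1{500\lambda},\qquad m=\lfloor\theta^2\rho\rfloor,\qquad h_0=\theta^3\rho.$$
Then $\theta\le1/2000$, $j_0=\lfloor\theta^4\rho\rfloor$, $h_0\ge2000$ and $m-j_0\ge\theta^2\rho/2$. Also
$$\log\frac{et}{\theta^4\rho}\le\lambda+4\log(500\lambda)\le50\lambda=\frac1{10\theta}.$$
Hence, for $\theta^4\rho\le y\le t$,
$$\#\{G\subseteq\mathbb Z/t:|G|\le y\}\le(et/y)^y\le e^{y/(10\theta)}.\tag{4}$$

Call a set *special* if it is a basis of a redundant set.

**Claim.** *For $m-j_0\le r\le m$, a uniformly random $r$-tuple of indices lists a special set of size $r$ with probability at most $3e^{-h_0}$.*

Let $S$ be a basis of a redundant set $F$. For $f\in F\setminus S$, let $\operatorname{supp}(f)\subseteq S$ be the support of the expansion of $x_f$ in this basis. These supports cover $S$, because an uncovered index would not lie in the span of the rest of $F$. Choose $G\subseteq F\setminus S$ minimal such that its supports cover $S$, and put $h=|G|$. We bound the probability of two cases separately.

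*Case 1: $h>h_0$.* By minimality, each $f\in G$ has an index $a_f\in\operatorname{supp}(f)$ lying in no other support from $G$. Let $J$ be the span of $S\setminus\{a_f:f\in G\}$. Modulo $J$, the vector $x_f$ is a nonzero multiple of $x_{a_f}$. So $a_f\in B(J)$ for every $f\in G$.

Thus some $h$ entries of the tuple lie in $B(J)$, where $J$ is the span of the other entries. Choose the $h$ positions and condition on the other entries. By Lemma 2.2, the probability is at most
$$\binom rh(64\lambda\theta^2)^h\le(64e\lambda\theta)^h=(64e/500)^h\le e^{-h}.$$
Here we used $r/h\le1/\theta$. Summing over $h>h_0$ gives at most $2e^{-h_0}$.

*Case 2: $h\le h_0$.* Say that a tuple is *minimal for $G$* if its vectors are independent, their span contains the span of $G$, and no proper subtuple has these properties. The tuple listing $S$ is minimal for $G$. For a fixed set $G$, let $p_G$ be the probability that a random $r$-tuple is minimal for $G$.

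To bound $p_G$, take a random $2r$-tuple and write its rank as $2r-\nu$. Exactly $\nu$ entries lie in the span of their predecessors. By (2), a given value of $\nu$ therefore has probability at most $\binom{2r}\nu(2\theta^2)^\nu$.

Each subtuple that is minimal for $G$ extends to a maximal independent subtuple. By uniqueness of expansions, an independent subtuple contains at most one subtuple that is minimal for $G$. So at most $\binom{2r}\nu$ subtuples are minimal for $G$. Taking expectations,
$$\binom{2r}rp_G\le\sum_\nu\binom{2r}\nu^2(2\theta^2)^\nu\le(1+\sqrt2\,\theta)^{4r}.$$
It follows that $p_G\le2^{-r}e^{6\theta r}\le e^{-r/2}\le e^{-\theta^2\rho/4}$. By (4), there are at most $e^{\theta^2\rho/10}$ choices of $G$. So Case 2 has probability at most $e^{-h_0}$, and the claim follows.

By the claim, for each such $r$ there are at most $3e^{-h_0}t^r/r!\le3e^{-h_0}t^m/m!$ special sets of size $r$.

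Suppose an independent $m$-set $I$ fails the proposition, with witness $F$. Choose $I'\subseteq F\cap I$ of size $m-j_0$ and extend it to a basis $S$ of $F$. Then $S$ is special and $m-j_0\le|S|\le m$. The set $I$ is determined by the three sets $S\setminus I'$, $I\setminus I'$ and $S$. The first two have size at most $j_0$, and the first determines $|S|$. By (4), the number of failing sets $I$ is at most
$$e^{h_0/5}\cdot3e^{-h_0}\,\frac{t^m}{m!}.$$
By (2), the number of independent $m$-sets is at least
$$\frac{t^m}{m!}\prod_{i<m}\Big(1-\frac id\Big)\ge e^{-m^2/d}\,\frac{t^m}{m!}\ge e^{-\theta h_0}\,\frac{t^m}{m!}.$$
This is larger, so some independent $m$-set does not fail. ∎

## 3. A vanishing theorem

We work over $\overline{\mathbb F}_q$ with $\overline{\mathbb Q}_\ell$-coefficients, where $\ell\nmid q$. Let $x_1,\dots,x_t$ be nonzero linear forms on $X=\mathbb A^d$ that span the dual space. For each $i$, let $R_i\subset\overline{\mathbb F}_q$ be finite and nonempty. For each $\alpha\in R_i$, let $\mathcal K_{i,\alpha}$ be a nontrivial Kummer sheaf on $\mathbb G_m$ of finite order prime to $q$. Put
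$$U=\{v\in X:x_i(v)\notin R_i\text{ for all }i\},\qquad\mathcal L=\bigotimes_i\bigotimes_{\alpha\in R_i}(x_i-\alpha)^*\mathcal K_{i,\alpha}.\tag{5}$$

We use four standard facts about the perverse $t$-structure. Let $Y$ be a separated variety and let $\mathcal M\in{}^pD^{\ge a}(Y)$.

* **(P1)** If $f:Y\to Y'$ has fibres of dimension at most $b$, then $Rf_*\mathcal M\in{}^pD^{\ge a-b}$ [BBD, 4.2.4].
* **(P2)** If $\mathcal M$ is supported on a closed set of dimension at most $b$, then $H^i(Y,\mathcal M)=0$ for $i<a-b$. This is (P1) for the map from that set to a point.
* **(P3)** If $Y$ is a union of $s$ affine open sets, then $H^i_c(Y,\mathcal M)=0$ for $i\le a-s$. This is Artin's theorem [BBD, 4.1.2] together with Mayer–Vietoris.
* **(P4)** If $Z\subseteq Y$ is closed and locally defined by $s$ equations, then $\mathcal M|_Z\in{}^pD^{\ge a-s}$. This is [BBD, 4.1.10] applied $s$ times.

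**Proposition 3.1.** *Let $0\le j_0<m$, and let $I$ be an independent set of size $m$. Suppose that every redundant set $F$ with $|F\cap I|\ge m-j_0$ has rank greater than $m$. Then $H^i(U,\mathcal L)=0$ for all $i\le j_0$.*

*Proof.* Embed $X$ in $\mathbb A^t$ by the $x_i$, and let $\overline X$ be its closure in $(\mathbb P^1)^t$. (This is the variety studied in [AB].) The additive group $X$ acts on $\overline X$ by translation, with $\infty$ fixed in each coordinate. Let $\iota:U\to\overline X$ be the open immersion, and put $\mathcal M=R\iota_*\mathcal L$. By (P1), $\mathcal M\in{}^pD^{\ge d}$. For $z\in\overline X$, put
$$F(z)=\{i:z_i\in R_i\}.$$

*Step 1: if $F(z)$ is not redundant, then $\mathcal M_z=0$.*

There are $a\in F(z)$ and $v\in X$ with $x_a(v)=1$ and $x_b(v)=0$ for all $b\in F(z)\setminus\{a\}$. Let $Y=\{y\in\overline X:y_a=z_a\}$. The map $(u,y)\mapsto y+uv$ identifies $\mathbb A^1\times Y$ with the open subset of $\overline X$ on which the $a$-th coordinate is finite. It sends $(0,z)$ to $z$.

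In these coordinates $x_a-z_a=u$, and the other functions $x_a-\alpha$ are units near $(0,z)$. For $b\ne a$ and $\alpha\in R_b$, we have
$$x_b-\alpha=(y_b-\alpha)\Big(1+\frac{u\,x_b(v)}{y_b-\alpha}\Big).$$
The last factor is a unit near $(0,z)$. Indeed, it equals $1$ if $b\in F(z)$. If $b\notin F(z)$, then $1/(y_b-\alpha)$ is regular at $z$, even when $z_b=\infty$.

Let $Y^\circ\subseteq Y$ be the open set where $y_b\notin R_b\cup\{\infty\}$ for all $b\ne a$. The pullback of a Kummer sheaf by a unit is étale locally trivial. Hence, étale locally at $(0,z)$, the open set $U$ coincides with $\mathbb G_m\times Y^\circ$, and $\mathcal L$ is isomorphic to $\mathcal K_{a,z_a}\boxtimes\mathcal L'$ for a lisse sheaf $\mathcal L'$ on $Y^\circ$.

The derived direct image of a nontrivial Kummer sheaf under $\mathbb G_m\to\mathbb A^1$ has zero stalk at $0$. The Künneth formula [BBD, 4.2.7] now gives $\mathcal M_z=0$.

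*Step 2: vanishing outside a closed set $Z$.*

Put $s=m-j_0\ge1$, and choose $\alpha_i\in R_i$ for each $i\in I$. Define a proper map
$$\pi:\overline X\to\operatorname{Sym}^m\mathbb P^1=\mathbb P^m,\qquad z\mapsto\sum_{i\in I}[z_i-\alpha_i].$$
The divisors containing $0$ with multiplicity at least $s$ form a linear subspace $P$ of codimension $s$. Put $Z=\pi^{-1}(P)$.

Since $I$ is independent, the fibres of $\pi|_U$ have dimension at most $d-m$. By (P1),
$$R\pi_*\mathcal M=R(\pi|_U)_*\mathcal L\in{}^pD^{\ge m}.$$
The complement of $P$ is a union of $s$ affine open sets. So (P3) gives
$$H^i_c(\overline X\setminus Z,\mathcal M)=H^i_c(\mathbb P^m\setminus P,R\pi_*\mathcal M)=0\qquad\text{for }i\le m-s=j_0.$$

*Step 3: vanishing on $Z$.*

Let $z\in Z$ have $\mathcal M_z\ne0$. Then $|F(z)\cap I|\ge s$, and $F(z)$ is redundant by Step 1. By hypothesis, $F(z)$ contains an independent set $G$ of size $m+1$. So $z$ lies in a fibre of the projection $\overline X\to(\mathbb P^1)^G$ over the finite set $\prod_{i\in G}R_i$.

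Translations permute the fibres over $\mathbb A^G$ transitively, so each of these fibres has dimension $d-m-1$. Hence $\mathcal M|_Z$ is zero or is supported in dimension at most $d-m-1$. By (P4), it lies in ${}^pD^{\ge d-s}$. So (P2) gives
$$H^i(Z,\mathcal M)=0\qquad\text{for }i<(d-s)-(d-m-1)=j_0+1.$$

Finally, $H^i(U,\mathcal L)=H^i(\overline X,\mathcal M)$. The exact sequence
$$H^i_c(\overline X\setminus Z,\mathcal M)\to H^i(\overline X,\mathcal M)\to H^i(Z,\mathcal M)$$
completes the proof. ∎

We also need a bound on Betti numbers. Over $\mathbb C$ it follows from D. Cohen's Morse inequalities [Co].

**Lemma 3.2.** *If $N=\sum_i|R_i|$, then $\dim H^i(U,\mathcal L)\le\binom Ni$ for all $i$.*

*Proof.* Since $U$ is affine, we may assume $i\le d$. Take a general flag of affine subspaces $X_0\subset\dots\subset X_d=X$. Put $U_i=U\cap X_i$ and $U_{-1}=\emptyset$.

By Deligne's affine weak Lefschetz theorem [K2, 3.4.1], the restriction $H^a(U_i,\mathcal L)\to H^a(U_{i-1},\mathcal L)$ is bijective for $a<i-1$ and injective for $a=i-1$. Also $H^a(U_i,\mathcal L)=0$ for $a>i$. So the relative cohomology of $(U_i,U_{i-1})$ is concentrated in degree $i$. It surjects onto $H^i(U_i,\mathcal L)$, into which $H^i(U,\mathcal L)$ injects. Writing $\operatorname{Eu}$ for the Euler characteristic, we get
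$$\dim H^i(U,\mathcal L)\le|\operatorname{Eu}(U_i,\mathcal L)-\operatorname{Eu}(U_{i-1},\mathcal L)|.$$

The sheaf $\mathcal L$ is trivialized by a cyclic étale cover of degree prime to $q$. Each nontrivial deck transformation has trace zero on the virtual compactly supported cohomology of this cover [DL, Theorem 3.2]. With Poincaré duality, this shows that $\operatorname{Eu}(U_i,\mathcal L)$ equals the compactly supported Euler characteristic of $U_i$.

By inclusion–exclusion, the difference above is $\sum(-1)^{|T|}$, taken over the sets $T$ of removed hyperplanes whose intersection is nonempty of codimension exactly $i$. By Whitney's broken circuit theorem (see [OT, Chapters 2–3]), the absolute value of this sum counts certain sets of $i$ hyperplanes. It is therefore at most $\binom Ni$. ∎

## 4. Character sums

**Proof of Theorem 4.** Regard $W$ as the set of $\mathbb F_q$-points of $X=\mathbb A^d$, where $d=\dim W$. The maps $x_i$ of Section 2 extend to linear forms on $X$ over $\overline{\mathbb F}_q$, with the same ranks of subsets.

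Let $n_b=[K(a_b):\mathbb F_q]$. The Lang isogeny gives a lisse rank one sheaf of finite order on the torus $\operatorname{Res}_{K(a_b)/\mathbb F_q}\mathbb G_m$ whose trace function is $\chi_b$. Over $\overline{\mathbb F}_q$ this torus is $\mathbb G_m^{n_b}$, and the sheaf is an external product of Kummer sheaves, each of the same order as $\chi_b$ (see [D1], [K1]).

In these coordinates, the map $w\mapsto w+a_b$ has components
$$x_u(w)+a_b^{q^u},\qquad u\bmod n_b.$$
For a fixed $i\bmod t$, the constants $a_b^{q^u}$ with $u\equiv i\pmod t$ are the $q^i$-th powers of the $K$-conjugates of the $a_b$. They are therefore distinct as $u$ and $b$ vary.

So our sum is the sum over $U(\mathbb F_q)$ of the trace function of a sheaf $\mathcal L$ of weight zero, where $(U,\mathcal L)$ is geometrically of the form (5) with $\sum|R_i|=N$. The dual of $\mathcal L$ has the same form.

Apply Propositions 2.3 and 3.1 and Lemma 3.2 to the dual, and use Poincaré duality. The geometric cohomology group $H_c^{2d-i}(U,\mathcal L)$ vanishes for $i<j$, and it always has dimension at most $\binom Ni$. By Deligne's theorem [D2, 3.3.1], its Frobenius eigenvalues have modulus at most $q^{d-i/2}$. The trace formula bounds our sum by
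$$|W|\sum_{i\ge j}\binom Niq^{-i/2}.$$
If $q^{-1/2}>j/N$, the theorem is trivial. Otherwise
$$\sum_{i\ge j}\binom Niq^{-i/2}\le\Big(\frac N{j\sqrt q}\Big)^j\sum_i\binom Ni\Big(\frac jN\Big)^i\le\Big(\frac{eN}{j\sqrt q}\Big)^j.\qquad∎$$

To treat an arbitrary subspace, we find a large spread subspace inside it. From now on, $\Lambda$, $j$ and $\Delta$ are as in (1).

**Proposition 4.1.** *Let $V\subseteq E$ be a subspace of dimension $d\ge1$. There is a subfield line $cK$ such that $W=V\cap cK$ has the following properties.*

1. *$\dim W>d/2$, $[E:K]<2n/d$ and $\Delta|W|\ge1$.*
2. *If $a\in E$ and $\chi$ is a character of $E^\times$ that is nontrivial on $K(a/c)^\times$, then for every subspace $W'\subseteq W$,*
$$\Big|\sum_{w\in W'}\chi(a+w)\Big|\le\Delta|W|.$$

*Proof.* Put $\rho=d/(2\Lambda)$ and start with $cK=E$. Whenever there is a subfield line $c'K'\subsetneq cK$ such that $V\cap c'K'$ has codimension less than $\rho$ in $V\cap cK$, replace $cK$ by $c'K'$. After $s\le\Lambda$ steps,
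$$d/2<\dim(V\cap cK)\le[K:\mathbb F_q]\le n/2^s,$$
so in fact $s<\Lambda-1$. Hence the process stops after fewer than $\Lambda$ steps.

At the end, $c^{-1}W$ is $\rho$-spread in $K$ and $\dim W>d/2$. Property 1 follows, since $\dim W\ge j$ and $\Delta\ge q^{-j}$.

If $W'$ has codimension greater than $\rho/2$ in $W$, this codimension is at least $j$, and the trivial bound gives property 2. Otherwise $c^{-1}W'$ is $(\rho/2)$-spread in $K$. We have
$$\log_2\frac{16n}{\rho/2}=4+\log_2\Lambda+\Lambda\le4\Lambda,\qquad\frac{\rho/2}{(2000\Lambda)^4}\ge\frac d{(600\Lambda)^5}.$$
So Theorem 4 applies with the value of $j$ in (1), with $a_1=a/c$ and $N\le n$. ∎

**Proof of Theorem 3.** Apply Proposition 4.1 to the direction space of $A$, and split $A$ into cosets $a+W$. The cosets with $\chi$ nontrivial on $K(a/c)^\times$ contribute at most $\Delta|A|$ in total. Every other coset lies in some $cK'$ with $K'\supseteq K$ and $\chi$ trivial on $K'^\times$. There are fewer than $2n/d$ such fields $K'$. This proves the inequality.

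Now suppose $d\ge C(\log q)^5q^{-1/2}n$, where $C\ge2e\cdot600^5$. Then $4n/d\le\sqrt q$, so $\Lambda\le\log q$ and $en/(j\sqrt q)\le e\cdot600^5/C\le1/2$. Therefore
$$\Delta\le2^{-d/(600\log q)^5},\tag{6}$$
which gives the last assertion. ∎

## 5. Primitive elements

The usual inclusion–exclusion loses too much to give uniformity under (A), so we use a sieve. The device of relabelling the sifting primes comes from Iwaniec [I], whose sieve Shoup [Sh] applied to primitive roots.

Write $|P|=P$ for a prime number $P$, and $|P|=q^{\deg P}$ for a monic irreducible $P\in\mathbb F_q[x]$.

**Lemma 5.1.** *Let $r\ge2$, and let $\mathcal P$ be a set of at most $r$ prime numbers and monic irreducible polynomials. Let $\mathcal E_P$, for $P\in\mathcal P$, be events in a finite probability space such that*
$$\Big|\Pr\Big(\bigcap_{P\in T}\mathcal E_P\Big)-\prod_{P\in T}|P|^{-1}\Big|\le\eta\qquad\text{for all }T\subseteq\mathcal P.$$
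*Then, for every $s\ge1$, the probability that none of them occurs is*
$$\big(1+O(e^{-s}+\eta r^{3s})\big)\prod_{P\in\mathcal P}(1-|P|^{-1}),$$
*with an absolute implied constant.*

*Proof.* List $\mathcal P$ as $P_1,P_2,\dots$ in order of nondecreasing norm. At most $2y$ members have norm at most $y$, so $|P_i|\ge i/2$. There are at most $q^u/u$ monic irreducibles of degree $u$. Together with Mertens' theorem, this gives, uniformly in $q$,
$$\sum_{y\le|P|\le z}|P|^{-1}\le2\log\frac{\log z}{\log y}+O(1)\qquad(2\le y\le z).$$
In a sum over $u\le i\le v$, the terms with $|P_i|>2v$ contribute at most $1$. Hence
$$\sum_{u\le i\le v}|P_i|^{-1}\le2\log\frac{\log2v}{\log2u}+O(1).\tag{7}$$

Let $p_i$ be the $i$-th prime. Then $p_i<r^2$ for $i\le r$, and $\log p_i\asymp\log2i$. Attach to each sample point the product of those $p_i$ for which $\mathcal E_{P_i}$ occurs. By (7), sifting these integers by the $p_i$, with densities $|P_i|^{-1}\le1/2$, is a sieve problem of dimension $2$ with absolute constants.

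The fundamental lemma of sieve theory [Ko, Theorem 18.11] gives the expected main term with relative error $O(e^{-s})$, up to a constant times the sum of the remainders to moduli at most $r^{2s}$. That sum is at most $\eta r^{2s}$. Finally, (7) gives $\prod(1-|P|^{-1})^{-1}\ll(\log2r)^2\ll r$. ∎

From now on, put $r=2n\log_2q$.

**Lemma 5.2.** *Fix $s\ge1$. If $C$ is large enough in terms of $s$, then (A) implies $\Delta r^{3s}\le2^{-C/4}$. If $C\ge2e\cdot600^5$, then under (B) we have $\Delta r^{3s}\to0$ uniformly in $d$ as $n\to\infty$ with $q$ fixed.*

*Proof.* The second assertion follows from (6). For the first, put $y=2n/d\ge2$. Then $\Lambda\le y$, so
$$en/j\le(e/2)\,600^5y^6\le y^{53}\le q^{53/C}.$$
Since $q\ge2^C$, we also have $n\le(n/j)2^j\le q^{54j/C}$, and $2\log_2q\le q^{\gamma}$ with $\gamma=\gamma(C)\to0$ as $C\to\infty$. For large $C$, therefore,
$$\Delta r^{3s}\le q^{\,j(-1/2+53/C+3s(54/C+\gamma))}\le q^{-j/4}\le2^{-C/4}.\qquad∎$$

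By choosing first $s$, then $C$, then $n_0(q)$, we may assume under (A) or (B) that $e^{-s}+\Delta r^{3s}$ is smaller than any prescribed absolute constant.

**Proof of Theorem 1.** Necessity was shown in the introduction. Let $g$ be admissible of degree $d$, and put $V=\ker g(\sigma)$. Let $x$ act as $\sigma$. By the normal basis theorem, $V\cong\mathbb F_q[x]/(g)$ as a module. The elements of $\mathbb F_q$-order $g$ are the generators of $V$. These are the elements lying in none of the submodules $PV$, for $P\mid g$ irreducible.

Take $cK$ and $W$ from Proposition 4.1. Both $W$ and $\sigma W$ lie in $V$ and have dimension greater than $d/2$, so they meet nontrivially. Hence $c^qK=cK$, that is, $c^{q-1}\in K$. Thus $W$ is a submodule, say $W=hV$ with $h\mid g$.

Let $a$ be a generator of $V$, and write $K(a/c)=\mathbb F_{q^u}$. The space $c\mathbb F_{q^u}$ is $\sigma$-stable and contains $a$, so it contains $V$. On this space $\sigma^u$ acts as multiplication by $b=c^{q^u-1}$, and
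$$b^{q-1}=(c^{q-1})^{q^u-1}=1.$$
So $b\in\mathbb F_q$ and $g\mid x^u-b$. Admissibility forces $u=n$.

Consequently $K(a'/c)=E$ for every $a'\in a+W$. By Proposition 4.1, **every nontrivial character sum over an affine subspace of $a+W$ has modulus at most $\Delta|W|$.**

Give $a+W$ the uniform measure. Let $\mathcal P$ consist of the primes dividing $q^n-1$ and the monic irreducible factors of $g$ that do not divide $h$. Then $|\mathcal P|\le r$. For a prime $P$, let $\mathcal E_P$ be the event of being a $P$-th power in $E$, with zero included. For a polynomial $P$, let $\mathcal E_P$ be the event of lying in $PV$.

If $P\mid h$, then $W\subseteq PV$, so $a+W$ does not meet $PV$. Hence the elements of $a+W$ that avoid all our events are exactly its primitive elements of $\mathbb F_q$-order $g$.

Given $T\subseteq\mathcal P$, let $L$ be the product of its primes and $D$ the product of its polynomials. Since $D$ is coprime to $h$, we have $W+DV=V$. So $Y=(a+W)\cap DV$ is an affine subspace of size $|W|q^{-\deg D}$. By orthogonality of the characters of order dividing $L$, the number of $L$-th powers in $Y$ differs from $|Y|/L$ by at most $\Delta|W|+1\le2\Delta|W|$. Lemma 5.1 therefore applies with $\eta=2\Delta$.

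The exact formula for $|Y|$ and inclusion–exclusion show that $a+W$ contains exactly $|W|\prod(1-|P|^{-1})$ generators of $V$, where the product is over the polynomials in $\mathcal P$. So the proportion of these generators that are primitive is
$$\big(1+O(e^{-s}+\Delta r^{3s})\big)\frac{\varphi(q^n-1)}{q^n-1}.$$
Summing over the cosets of $W$ that contain a generator gives the stated count, with $\vartheta=O(e^{-s}+\Delta r^{3s})$ for every $s\ge1$. Both assertions about $\vartheta$ follow from Lemma 5.2. ∎

**Proof of Theorem 2.** Let $A$ be the affine subspace, and apply Proposition 4.1 to its direction space. Let $K_1$ be the field generated over $K$ by $c^{-1}A$. Then $A\subseteq cK_1$, so we may assume that $cK_1$ contains a primitive element.

For each field $K'$ with $K\subseteq K'\subsetneq K_1$, we have $|A\cap cK'|\le|A|/q$. There are fewer than $2n/d\le q$ such fields. So some $a\in A$ satisfies $K(a/c)=K_1$.

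If a prime $P$ divides $[E^\times:K_1^\times]$, then $K_1^\times$ consists of $P$-th powers in $E$. Since $cK_1^\times$ contains a primitive element, none of its elements is a $P$-th power.

Let $\mathcal P$ be the set of the remaining prime divisors of $q^n-1$. A nontrivial character whose order is a product of primes in $\mathcal P$ is nontrivial on $K_1^\times$. As in the previous proof, Lemma 5.1 applies to $a+W$ with $\eta=2\Delta$. The proportion of elements that are not $P$-th powers for any $P\in\mathcal P$ is therefore at least
$$\frac12\prod_{P\in\mathcal P}\Big(1-\frac1P\Big)\ge\frac1{2(|\mathcal P|+1)}\ge\frac1{2r}>\Delta\ge\frac1{|W|}.$$
So one of these elements is nonzero, and it is primitive. ∎

## 6. Two further consequences

Let $Q=p^f\equiv3\pmod4$ with $p$ prime, and let $\chi$ be a character of $\mathbb F_{Q^2}^\times$ of order $4$. The *Peisert graph* joins $x,y\in\mathbb F_{Q^2}$ when $\chi(x-y)\in\{1,i\}$. Mullin conjectured that $\mathbb F_Q$ is its only maximum clique containing $0$ and $1$. Asgarli and Yip [AY] proved this for $p>8.2f^2$. Using Theorem 3 in their approach removes the dependence on $f$.

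**Corollary 5.** *There is an absolute constant $p_0$ such that Mullin's conjecture holds whenever $p\ge p_0$.*

*Proof.* By [AY, Theorem 1.2], a maximum clique $A$ containing $0$ and $1$ is an $\mathbb F_p$-subspace of size $Q$. Since $\chi$ takes only the values $1$ and $i$ on $A\setminus\{0\}$, we have $|\sum_{a\in A}\chi(a)|\ge(Q-1)/\sqrt2$.

Apply Theorem 3 with $q=p$ and $n=2d=2f$. For large $p$, we have $\Delta=O(p^{-1/2})$ uniformly in $f$. If $A$ lay in no proper subfield line, then $M\le Q/p$, which is a contradiction for large $p$. So $A$ lies in a proper subfield line. Since $1\in A$ and $|A|=Q$, it follows that $A=\mathbb F_Q$. ∎

The Paley graph conjecture predicts a power saving in $\sum_{a\in A,\,b\in B}\chi(a+b)$ for sets whose size is any fixed power of the size of the field, barring subfield obstructions. We obtain this in the following setting when one set has small doubling.

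**Corollary 6.** *Let $\varepsilon>0$, and let $p\ge p_0(\varepsilon)$ be prime. There is $\delta>0$ such that the following holds for all sufficiently large primes $n$. If $A,B\subseteq\mathbb F_{p^n}$ satisfy $|A|,|B|\ge p^{\varepsilon n}$ and $|A+A|\le p^{\delta n}|A|$, then every nontrivial multiplicative character $\chi$ satisfies*
$$\Big|\sum_{a\in A}\sum_{b\in B}\chi(a+b)\Big|\le p^{-\delta n}|A||B|.$$

*Proof.* By the polynomial Freiman–Ruzsa theorem [GGMT], $A$ is covered by $R\le(2p^{\delta n})^{O(p^3)}$ cosets of an $\mathbb F_p$-subspace $W$ with $|W|\le|A|$. For small $\delta$ and large $n$, we have $\dim W\ge\varepsilon n/2+1$. Since $n$ is prime, $W$ is $(\varepsilon n/2)$-spread.

For $p\ge p_0(\varepsilon)$, Theorem 4 with $N=2n$ gives $\kappa=\kappa(\varepsilon)>0$ such that
$$\Big|\sum_{w\in W}\chi(w+b)\overline\chi(w+b')\Big|\le2^{-\kappa n}|W|\qquad\text{for all }b\ne b'\text{ in }\mathbb F_{p^n}.$$
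Apply Cauchy–Schwarz in $a$ and extend the sum over $a$ to the covering cosets. The square of the modulus of the double sum is then at most
$$|A|\,R\,|W|\,\big(|B|+2^{-\kappa n}|B|^2\big)\le R\,(p^{-\varepsilon n}+2^{-\kappa n})\,|A|^2|B|^2.$$
This suffices when $\delta$ is small enough in terms of $p$ and $\varepsilon$. ∎
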